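\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\lend}{{\vdash}}
\newcommand{\rend}{{\dashv}}
\newcommand{\ip}[1]{\medskip\noindent\emph{#1.}}

\title{Finitely presented simple quotients of mapping class groups}
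\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping class group of a surface of complexity at least two maps onto an infinite, finitely presented simple group. Equivalently, it has a maximal normal subgroup of infinite index that is the normal closure of finitely many elements. The kernel can be chosen so that its noncentral elements are all pseudo-Anosov, and the quotient can be made to contain any given finitely generated group with solvable word problem. The analogous result holds for $\Out(F_n)$ with $n\geq 3$, and for acylindrically hyperbolic groups whose projections are computable in a suitable sense. As an application, closed surface groups have infinite, finitely presented, simple characteristic quotients. The proof uses waypoints in a projection complex to produce a noncommutative Gr\"obner basis, and then enlarges this basis until it defines a finitely presented simple algebra.
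\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the largest proper normal subgroups of the mapping class group $\Mod(S)$. We ask how much of the group can be killed by finitely many relations without making the quotient finite. The answer is that one can go all the way to a simple group.

\subsection{Overview}
Much of what is known about normal closures in $\Mod(S)$ comes from negative curvature. Dahmani--Guirardel--Osin \cite{DGO} showed that a suitable power of a pseudo-Anosov element has free, purely pseudo-Anosov normal closure. Clay--Mangahas--Margalit \cite{CMM} carried the method over to projection complexes and found normal right-angled Artin subgroups, and Dahmani \cite{Dah} described the normal closure of deep powers of Dehn twists.

The quotients that have been analyzed by these methods are again acylindrically hyperbolic \cite{DHS,CM,BHMS}, so they have uncountably many normal subgroups. One can reach a simple quotient by adding relations infinitely many times, as in the work of Coulon--Fournier-Facio \cite{CFF}, but the resulting groups are not finitely presentable. Our main result says that finitely many relations suffice:
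\begin{quote}
\emph{The normal closure of finitely many pseudo-Anosov elements can be purely pseudo-Anosov and yet be a maximal normal subgroup.}
\end{quote}
To our knowledge, no infinite, finitely presented simple quotient was known for the mapping class group of a closed surface of genus at least three, or for $\Out(F_n)$ with $n\geq 4$.

\subsection{Statement of the main result}
Let $S_{g,p}$ be the orientable surface of genus $g$ with $p$ punctures, and assume $3g-3+p\geq2$. The center of $\Mod(S_{g,p})$ is then trivial, except for $S_{2,0}$ and $S_{1,2}$, where it has order two. Translation length always means stable translation length.

\begin{theorem}\label{thm:main}
Let $S=S_{g,p}$ with $3g-3+p\geq 2$, let $\Lambda$ be a finitely generated group with solvable word problem, and let $\ell>0$. There is a normal subgroup $N$ of $\Mod(S)$ with the following properties:
\begin{enumerate}
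\item $\Mod(S)/N$ is an infinite, finitely presented simple group that contains a copy of $\Lambda$, and
\item every noncentral element of $N$ is pseudo-Anosov, with translation length greater than $\ell$ on the curve graph.
\end{enumerate}
\end{theorem}

By (1), $N$ is the normal closure of a finite set. By (2), when the center is trivial, every reducible subgroup of $\Mod(S)$ embeds in the simple quotient.

\begin{theorem}\label{thm:out}
Let $n\geq3$, and let $\Lambda$ and $\ell$ be as above. Then $\Out(F_n)$ maps onto an infinite, finitely presented simple group containing $\Lambda$, in such a way that every nontrivial element of the kernel is fully irreducible, with translation length greater than $\ell$ on the free factor graph.
\end{theorem}

\subsection{First consequences}
Let $S$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item A finitely generated group has solvable word problem if and only if it embeds in a finitely presented simple quotient of $\Mod(S)$. The ``if'' direction is the classical fact that finitely presented simple groups have solvable word problem.
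\item Letting $\ell$ grow, we see that $\Mod(S)$ modulo its center is a limit of infinite, finitely presented simple groups in the space of marked groups. The same is true of $\Out(F_n)$ for $n\geq3$.
\item Every noncentral normal subgroup of $\Mod(S)$ maps onto an infinite, finitely presented simple group, since it is not contained in $N$ when $\ell$ is large. This applies to the Torelli group and to each term of the Johnson filtration.
\item The subgroup $N$ lies in no proper subgroup of finite index. Normal subgroups that lie in no proper level $m$ subgroup, and in no proper normal subgroup of finite index, are constructed in \cite{CMM}. Ours lies in no larger proper normal subgroup at all.
\end{enumerate}

Coulon--Fournier-Facio constructed infinite simple characteristic quotients of free groups and surface groups. For free groups they asked whether such a quotient can be finitely presented \cite[Question~6.2]{CFF}. We answer the analogous question for surface groups.

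\begin{corollary}\label{cor:char}
For $g\geq2$, the group $\pi_1(S_{g,0})$ has a characteristic subgroup whose quotient is infinite, finitely presented and simple.
\end{corollary}

\subsection{Which groups?}\label{sec:which}
Acylindrical hyperbolicity alone does not give the conclusion of Theorem~\ref{thm:main}. Miller \cite{Mil} constructed a nontrivial finitely presented group $M$ all of whose nontrivial quotients have unsolvable word problem, and so $M*M$ has no finitely presented simple quotient. Some algorithmic hypothesis is needed.

\ip{Effective actions}
Let a finitely generated group $G$ act coboundedly by isometries on a hyperbolic geodesic space $\X$ with basepoint $o$. A \emph{Schottky subgroup} is a finitely generated free subgroup whose orbit map is a quasi-isometric embedding. We call the action \emph{effective} if $G$ has solvable word problem and if, for each Schottky subgroup $H$, there are a constant $K$ and algorithms for the following two tasks.
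\begin{enumerate}[label=(E\arabic*)]
\item Given $g\in G$, find $h\in H$ so that $ho$ is within $K$ of a nearest point to $go$ in $Ho$.
\item Given $g\in G$, find a finite subset of $G$ that meets every coset $xH$ for which $o$ and $go$ have nearest points in $xHo$ that are more than $K$ apart.
\end{enumerate}
No uniformity in $H$ is required. We call the action \emph{admissible} if it is effective, some element of $G$ is a loxodromic WPD element in the sense of \cite{BF02}, and $G$ is not virtually cyclic and has no nontrivial finite normal subgroup.

\begin{theorem}\label{thm:general}
Suppose that $G_1,\dots,G_k$ have admissible actions. Let $\Lambda$ be a finitely generated group with solvable word problem and let $\ell>0$. There is an infinite, finitely presented simple group $Q$ that contains $\Lambda$, and there are surjections $G_i\to Q$ whose kernels contain no nontrivial element of translation length at most $\ell$.
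\end{theorem}

We do not know whether solvability of the word problem could replace effectiveness.

\subsection{Waypoints and simple algebras}
The group $Q$ is the unit group of a simple algebra $R$ over $\F_2$. It is also a group of elementary matrices over $R$, so it has property (T) by \cite{EJ}. The construction has three parts.

\ip{From geometry to an algebra}
We consider projections between the cosets of a Schottky subgroup $H$. Clay--Mangahas--Margalit use \emph{waypoints}, vertices that a geodesic cannot avoid, to show that certain words are nontrivial. We use them to obtain a complete rewriting system for $G$ relative to $H$ in which only finitely many elements of $H$ occur. Because of this finiteness, $H$ can be replaced by a group of matrices over a free algebra $\F_2\langle t_0,t_1,t_2\rangle$ without losing completeness. The result is a kind of Dehn filling for the group algebra of $G$, in which the letters $t_i$ remain available for further relations. We need projections that satisfy the exact form of the Behrstock inequality discovered by Bestvina--Bromberg--Fujiwara--Sisto \cite{BBFS}. A different small cancellation theory for rings is developed in \cite{AKPR}.

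\ip{From an algebra to a simple algebra}
Our main technical theorem, Theorem~\ref{thm:close}, adds relations that make the algebra simple, finitely presented, and generated by the $t_i$. The last property is what makes $G$ map \emph{onto} the unit group. Here we borrow ideas from the recent proof of the Boone--Higman conjecture by OpenAI \cite{OAI}: a finite presentation in the style of Murskii \cite{Mur} that refers to itself through the recursion theorem, elements that select individual basis vectors, and the use of Steinberg groups. That work produces embeddings, and its theorems do not give quotients. We do not use them, and so we also obtain another proof of the embedding theorem.

\ip{From a simple algebra to a simple group}
Finally we show that $R^\times$ is simple and is isomorphic to a Steinberg group, which is finitely presented by a theorem of Krsti\'c--McCool \cite{KM}. For the binary Leavitt algebra, the comparison with the Steinberg group is due to Khanh \cite{Kha}.

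\subsection{Outline of the paper}
Section~\ref{sec:proj} constructs computable exact projections, and Section~\ref{sec:way} derives the rewriting system for $G$. Section~\ref{sec:alg} converts it into a rewriting system for an algebra. Section~\ref{sec:close} proves the main technical theorem, and Section~\ref{sec:units} treats unit groups; these two sections involve no geometry. We prove Theorem~\ref{thm:general} in Section~\ref{sec:proof}. In Section~\ref{sec:apps} we check that the curve graph and the free factor graph give admissible actions, and deduce the remaining results.

\section{Projections}\label{sec:proj}

We first give the version of the projection axioms of \cite{BBF} that we will use. We then construct projections from an admissible action and make them exact.

\subsection{The definition}
Let $H$ be a finitely generated free subgroup of $G$, with word length $|\cdot|$ in a fixed basis, and let $\Y=G/H$. Suppose that for all distinct $X,Y\in\Y$ we have an element $\pi_Y(X)\in Y$, and that $\pi_{gY}(gX)=g\pi_Y(X)$ for all $g\in G$. For $X,Z\neq Y$ we set
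\[
d_Y(X,Z)=|\pi_Y(X)^{-1}\pi_Y(Z)|,
\]
and we write $\Y_K(X,Z)$ for the set of $Y\neq X,Z$ with $d_Y(X,Z)>K$. We call $\pi$ a \emph{projection system} with constant $\theta\geq1$, an integer, if the following hold.
\begin{enumerate}[label=(P\arabic*)]
\item If $d_Y(X,Z)>\theta$, then $d_X(Y,Z)\leq\theta$.
\item Each set $\Y_\theta(X,Z)$ is finite.
\end{enumerate}
The system is \emph{exact} if $d_Y(X,Z)>\theta$ implies $\pi_X(Y)=\pi_X(Z)$. It is \emph{computable} if the word problem for $G$ and the membership problem for $H$ are solvable, and if $\pi_Y(X)$ and the finite set $\Y_\theta(X,Z)$ can be computed from coset representatives.

\subsection{Projection systems from admissible actions}
Fix an admissible action of $G$ on $\X$. The first lemma is a variant of \cite[Theorem~6.14]{DGO}. We include the argument because we need to work in the given space $\X$.

\begin{lemma}\label{lem:H}
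There is a Schottky subgroup $H$ of rank $6$ so that the nearest-point projections to $Ho$ of the sets $xHo$ with $x\notin H$ have uniformly bounded diameter.
\end{lemma}

\begin{proof}
Since $G$ has no nontrivial finite normal subgroup, there is a WPD element $f$ whose elementary closure is $\langle f\rangle$; see \cite[Section~5]{AMS}. Call $x\langle f\rangle o$ the axis of the coset $x\langle f\rangle$. By the WPD property, for each $C$ the $C$--neighborhoods of the axes of distinct cosets meet in sets of uniformly bounded diameter \cite[Section~6.1]{DGO}. In particular, only the identity fixes two distinct cosets.

Choose $c\notin\langle f\rangle$ and a large integer $L$, and let $H$ be generated by
\[
s_i=f^{iL}\,c\,f^{(12+i)L}\,c\,f^{iL},\qquad 1\leq i\leq 6.
\]
A reduced word in the $s_i$ has the form $f^{k_0}c^{\pm1}f^{k_1}\cdots c^{\pm1}f^{k_m}$, where each $k_j$ is a nonzero multiple of $L$. The exponent $\pm(12+i)L$ occurs exactly in the middle of a letter $s_i^{\pm1}$. The corresponding path in $\X$ consists of long segments of axes joined by short connectors, and consecutive segments belong to distinct cosets. The Gromov products at the corners are therefore bounded independently of $L$. For large $L$, these paths are quasi-geodesics with constants independent of $L$. Thus $H$ is a Schottky subgroup with basis $s_1,\dots,s_6$.

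Suppose that $xHo$ has very large projection to $Ho$, in terms of $L$. Then there are two such paths $\gamma$ and $\gamma'$ so that $\gamma$ and $x\gamma'$ fellow travel, in the same direction and at a distance independent of $L$, along many letters. Segments belonging to distinct cosets fellow travel only for a length bounded independently of $L$. Hence, away from the ends of the overlap, the two paths visit the same cosets in the same order, and corresponding exponents differ by less than $L$. Corresponding exponents are therefore equal.

It follows that the middle segment of a letter of $\gamma$, read from some $h\in H$, corresponds to the middle segment of the same letter of $x\gamma'$, read from some $xh'\in xH$. The preceding segments also correspond. So $h^{-1}xh'$ fixes two distinct cosets of $\langle f\rangle$, and $x\in H$.
\end{proof}

The subgroup $H$ is malnormal, since a nontrivial intersection $H\cap xHx^{-1}$ would give an unbounded projection. We say that a projection system on $G/H$ is \emph{geometric} if $\pi_Y(X)o$ is uniformly close to the nearest-point projection of $Xo$ to $Yo$.

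\begin{lemma}\label{lem:system}
There is a computable geometric projection system on $G/H$.
\end{lemma}

\begin{proof}
Let $q\colon G\to H$ be the function computed in (E1). There is a finite ball $B\subset H$ so that $h\in q(h)B$ for $h\in H$. By Lemma~\ref{lem:H}, we may also assume that $hq(g)\in q(g')B$ whenever $g\notin H$, $h\in H$ and $g'\in hgH$.

The first property solves the membership problem for $H$. By the second, given $g,g'\notin H$, we can decide whether there is an $h\in H$ with $g'H=hgH$, and find it, by testing the finite set $q(g')Bq(g)^{-1}$. By malnormality $h$ is unique.

Fix a computable enumeration of $G$. Given $g\notin H$, find the first element $g_0$ of $HgH$, write $gH=hg_0H$, and set $\pi_H(gH)=hq(g_0)$. This is $H$--equivariant, so it extends to a $G$--equivariant family $\pi_Y$, which is computable and geometric. For large $\theta$, property (P1) is the usual Behrstock inequality for uniformly quasi-convex subsets of a hyperbolic space with bounded mutual projections \cite[Lemma~4.47]{DGO}. For large $\theta$, the finite set given by (E2) meets every coset in $\Y_\theta(H,gH)$. This gives (P2) and allows us to compute that set.
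\end{proof}

\subsection{Exact projections}
Apart from computability, the next proposition is a form of \cite[Theorem~4.1]{BBFS}. We give a recursive construction.

\begin{proposition}\label{prop:exact}
Given a computable projection system $\pi$ with constant $\theta$, there is a computable exact projection system $\pi'$ with constant $9\theta$ so that $|\pi_X(Z)^{-1}\pi'_X(Z)|\leq\theta$ for all $X\neq Z$.
\end{proposition}

\begin{proof}
All distances in the proof refer to $\pi$.

\ip{Step 1: An order}
For distinct $Y,W\in\Y_{3\theta}(X,Z)$, write $Y<W$ if $d_Y(X,W)>\theta$. In this case (P1) gives $d_W(X,Y)\leq\theta$, so $d_W(Y,Z)>\theta$, and so $d_Y(W,Z)\leq\theta$. If $Y<W$ fails, then $d_Y(W,Z)>\theta$, so $d_W(Y,Z)\leq\theta$, and so $W<Y$. If $Y<W<V$, then $d_W(Y,V)>\theta$, so $d_Y(W,V)\leq\theta$, and so $d_Y(X,V)\geq d_Y(X,Z)-2\theta>\theta$. Thus $<$ is a total order.

\ip{Step 2: Descents}
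A \emph{descent} from $Y_0$ toward $Z$ is a sequence $Y_0,Y_1,\dots$ with $Y_{i+1}\in\Y_{3\theta}(Y_i,Z)$. We claim that $Y_i\in\Y_{2\theta}(Y_0,Z)$ for $i\geq1$. Suppose this holds for $i$. As $d_{Y_i}(Y_{i+1},Z)\leq\theta$, we have $d_{Y_i}(Y_0,Y_{i+1})>\theta$. Hence $d_{Y_{i+1}}(Y_0,Y_i)\leq\theta$, which gives the claim for $i+1$. Applying the claim to each tail, we see that the terms of a descent are distinct. By (P2), there are only finitely many descents from $Y_0$ toward $Z$.

\ip{Step 3: The definition}
For $X\neq Z$ we define a coset $\nu(X,Z)\neq X$ by induction on the maximal length of a descent from $X$ toward $Z$. A \emph{candidate} for $(X,Z)$ is a coset $Y\in\Y_{3\theta}(X,Z)$ with
\[
d_Y(X,\nu(Y,Z))>5\theta.
\]
Let $\nu(X,Z)$ be the least candidate, or $Z$ if there is none, and set $\pi'_X(Z)=\pi_X(\nu(X,Z))$. This is equivariant and computable. By (P1) we have $d_X(\nu(X,Z),Z)\leq\theta$, which is the required estimate. It also shows that every candidate lies in $\Y_{4\theta}(X,Z)$.

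\ip{Step 4: Exactness}
The distances for $\pi$ and $\pi'$ differ by at most $2\theta$. So it remains to show that $d_W(X,Z)>7\theta$ implies $\nu(X,Z)=\nu(X,W)$.

Let $U$ be any term of a descent from $X$ toward $W$. By Step 2 and (P1) we have $d_W(X,U)\leq\theta$, so $d_W(U,Z)>6\theta$. Thus $U\neq Z$, and $W$ is a candidate for $(U,Z)$. We prove that $\nu(U,Z)=\nu(U,W)$, assuming inductively that $\nu(Y,Z)=\nu(Y,W)$ for all $Y\in\Y_{3\theta}(U,W)$.

If $Y<W$ is a candidate for $(U,Z)$, then $d_Y(U,W)\geq d_Y(U,Z)-\theta>3\theta$, so $Y$ is a candidate for $(U,W)$. Conversely, if $Y$ is a candidate for $(U,W)$, then $d_Y(U,\nu(Y,Z))>5\theta$, so $Y$ is a candidate for $(U,Z)$, and $Y<W$. The orders for the pairs $(U,Z)$ and $(U,W)$ are defined by the same condition. Therefore $\nu(U,Z)=\nu(U,W)$.
\end{proof}

\section{Waypoints and normal forms}\label{sec:way}

In this section and the next, we fix a computable exact projection system on $G/H$ with constant $\theta$. A \emph{waypoint} for $(X,Z)$ is an element of $\Y_{6\theta}(X,Z)$. We construct a metric for which the waypoints are exactly the points between $X$ and $Z$, and use it to rewrite words in $G$.

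\subsection{A metric}
Given distinct cosets $X,Y,Z$, call $W\in\Y_{2\theta}(X,Z)\setminus\{Y\}$ \emph{exceptional} if $\pi_W(Y)\notin\{\pi_W(X),\pi_W(Z)\}$. The next lemma is a version of the tripod property in \cite{BBFS}.

\begin{lemma}\label{lem:tripod}
If $d_Y(X,Z)>2\theta$, then no coset is exceptional and $d_X(Y,Z)=d_Z(X,Y)=0$. In all cases, at most two cosets are exceptional.
\end{lemma}

\begin{proof}
Suppose $d_Y(X,Z)>2\theta$. For any $W\neq X,Y,Z$, one of $d_Y(X,W)$ and $d_Y(W,Z)$ exceeds $\theta$. By exactness,
\begin{equation}\label{eq:split}
\pi_W(Y)\in\{\pi_W(X),\pi_W(Z)\}.
\end{equation}
Together with exactness at $X$ and $Z$, this gives the first statement.

Now let $W,W'\in\Y_{2\theta}(X,Z)$ be distinct. By \eqref{eq:split} and exactness, after possibly exchanging them we have $\pi_W(W')=\pi_W(Z)$ and $\pi_{W'}(W)=\pi_{W'}(X)$. Write $W\prec W'$ in this case. Any three exceptional cosets can be labeled so that $W_1\prec W_2$ and $W_2\prec W_3$. Then $d_{W_2}(W_1,W_3)>2\theta$, so $d_{W_2}(W_i,Y)>\theta$ for $i=1$ or $i=3$. This gives $\pi_{W_i}(Y)=\pi_{W_i}(W_2)$, contrary to $W_i$ being exceptional.
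\end{proof}

Let $\kappa=4\theta+1$ and let $\phi(d)=\min\{\kappa,\max\{0,d-2\theta\}\}$. We set $\omega(X,X)=0$ and, for $X\neq Z$,
\[
\omega(X,Z)=\kappa+\sum_{W\neq X,Z}\phi(d_W(X,Z)).
\]
This function is $G$--invariant, integer valued and computable.

\begin{lemma}\label{lem:metric}
For $Y\neq X,Z$ we have $\omega(X,Z)\leq\omega(X,Y)+\omega(Y,Z)$, with equality if and only if $Y$ is a waypoint for $(X,Z)$. In the case of equality, the other waypoints for $(X,Z)$ are exactly the waypoints for $(X,Y)$ and for $(Y,Z)$.
\end{lemma}

\begin{proof}
The case $X=Z$ is clear. Suppose that $d_Y(X,Z)>2\theta$. By \eqref{eq:split}, for each $W\neq X,Y,Z$, one of $d_W(X,Y)$ and $d_W(Y,Z)$ is zero and the other equals $d_W(X,Z)$. This gives the last statement, as well as
\[
\omega(X,Z)=\omega(X,Y)+\omega(Y,Z)-\kappa+\phi(d_Y(X,Z)).
\]
For an integer $d$ we have $\phi(d)=\kappa$ exactly when $d>6\theta$, so this case is done.

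Suppose that $d_Y(X,Z)\leq2\theta$. For a coset $W$ that is not exceptional, we have $\phi(d_W(X,Z))\leq\phi(d_W(X,Y))+\phi(d_W(Y,Z))$. For an exceptional coset the same holds up to an error of $2\theta$, since $\phi(d+d')\leq\phi(d)+\phi(d')+2\theta$. By Lemma~\ref{lem:tripod},
\[
\omega(X,Z)\leq\omega(X,Y)+\omega(Y,Z)-\kappa+4\theta<\omega(X,Y)+\omega(Y,Z).\qedhere
\]
\end{proof}

\subsection{Reduced words}
Two cosets are \emph{adjacent} if they are distinct and have no waypoint. These pairs are the edges of the associated projection complex. An \emph{atom} is an element $a\in G$ so that $H$ and $aH$ are adjacent, $\pi_H(aH)=1$, and $\pi_{aH}(H)=a$. The set $\A$ of atoms is decidable. We write $\omega(a)=\omega(H,aH)$.

Let $\W$ be the free product of $H$ with the free monoid on $\A$. Its elements are the words
\[
h_0a_1h_1\cdots a_nh_n,\qquad h_i\in H,\quad a_i\in\A,\quad n\geq0.
\]
Such a word is \emph{reduced} if $|h_i|>6\theta$ for $0<i<n$.

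\begin{lemma}\label{lem:normal}
Each $g\in G$ is represented by a unique reduced word, and this word can be computed from $g$. It satisfies $\sum\omega(a_i)=\omega(H,gH)$. If $g\notin H$, then the waypoints for $(H,gH)$ are the cosets $Y_i=h_0a_1\cdots h_{i-1}a_iH$ with $0<i<n$, and
\begin{equation}\label{eq:entries}
h_0=\pi_H(gH),\qquad |h_i|=d_{Y_i}(H,gH)\quad(0<i<n),\qquad gh_n^{-1}=\pi_{gH}(H).
\end{equation}
\end{lemma}

\begin{proof}
A word representing $g$ gives a path $H=Y_0,Y_1,\dots,Y_n=gH$ of adjacent cosets. By equivariance, $\pi_{Y_i}(Y_{i-1})=h_0a_1\cdots a_i$ and $\pi_{Y_i}(Y_{i+1})=h_0a_1\cdots a_ih_i$. These formulas show that words representing $g$ correspond bijectively to such paths. The word is reduced exactly when each interior $Y_i$ is a waypoint for its two neighbors.

For existence, take a longest sequence of distinct cosets from $H$ to $gH$ with $\sum\omega(Y_{i-1},Y_i)=\omega(H,gH)$. By Lemma~\ref{lem:metric}, it is a path whose word is reduced.

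For uniqueness, consider the path of a reduced word with $n\geq1$. We show by induction on $n$ that $Y_n\neq Y_0$ and that the waypoints for $(Y_0,Y_n)$ are $Y_1,\dots,Y_{n-1}$. This is clear for $n=1$. For $n\geq2$, the inductive hypothesis and exactness give $\pi_{Y_{n-1}}(Y_0)=\pi_{Y_{n-1}}(Y_{n-2})$. So $Y_{n-1}$ is a waypoint for $(Y_0,Y_n)$, and Lemma~\ref{lem:metric} completes the induction. The order of the $Y_i$ is determined because $\omega(Y_0,Y_i)$ increases with $i$. This proves uniqueness and computability, and \eqref{eq:entries} follows from exactness.
\end{proof}

For $a,a'\in\A$ and $|h|\leq6\theta$, let $[aha']$ denote the reduced word representing $aha'$. A \emph{reduction} in $\W$ replaces a subword $aha'$ by $[aha']$. The point of the next proposition is that the bounds do not depend on the atoms.

\begin{proposition}\label{prop:reduction}
If $[aha']=h_0b_1h_1\cdots b_nh_n$, then
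\[
n\leq3,\qquad \sum|h_i|\leq36\theta,\qquad\text{and}\qquad\sum\omega(b_i)<\omega(a)+\omega(a').
\]
Consequently, every maximal sequence of reductions of a word ends in the reduced word representing the same element of $G$.
\end{proposition}

\begin{proof}
Let $X=H$, $Y=aH$ and $Z=aha'H$. Since $d_Y(X,Z)=|h|$, the coset $Y$ is not a waypoint for $(X,Z)$, and Lemma~\ref{lem:metric} gives the third inequality. If $X=Z$, then $aha'=\pi_Z(Y)=\pi_X(Y)=1$ and we are done.

Assume $X\neq Z$. The coset $Y$ is adjacent to both $X$ and $Z$. So each waypoint $W$ for $(X,Z)$ is exceptional and satisfies $d_W(X,Z)\leq12\theta$. There are at most two of these, so $n\leq3$. Finally, \eqref{eq:entries} gives $|h_0|=d_X(Y,Z)\leq6\theta$ and $|h_n|=d_Z(X,Y)\leq6\theta$.
\end{proof}

\section{From waypoints to algebras}\label{sec:alg}

We now replace each atom by a matrix of indeterminates. We first recall the language of rewriting systems. All algebras are associative and unital, over $\F_2$.

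\subsection{Rewriting systems}
Let $\sfA$ be a countable well-ordered alphabet in which each letter has a positive integer weight. The weight $\wt(w)$ of a word is the sum of the weights of its letters. We order words by weight, and then lexicographically. This is a well-order that is compatible with multiplication.

A \emph{rule} $w\to f$ consists of a word $w$ of length at least two and an element $f\in\F_2\langle\sfA\rangle$ whose monomials are smaller than $w$. A \emph{system} is a set of rules with distinct left sides. Its \emph{algebra} is the quotient of $\F_2\langle\sfA\rangle$ by the relations $w=f$. A word is \emph{irreducible} if no subword is a left side.

For a word $z$, let $I_z$ be the span of the elements $x(w-f)y$, where $w\to f$ is a rule and $x,y$ are words with $xwy<z$. An \emph{ambiguity} is a word $z$ that is covered by two occurrences of left sides having a letter in common. It is \emph{resolvable} if the results of applying the two rules to $z$ differ by an element of $I_z$. This holds in particular if both results can be rewritten to the same element. A system is \emph{complete} if all ambiguities are resolvable. Bergman's diamond lemma \cite[Theorem~1.2]{Ber} states that the irreducible words of a complete system form a basis for its algebra. In particular, the algebra is nonzero.

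A system is \emph{computable} if the alphabet, its order and the set of left sides are decidable, and the weights and right sides are computable.

\subsection{The system associated to $G$}
Let $r\geq6\theta$ be an integer, let $B_r$ be the ball of radius $r$ in $H$, and let $I$ be a finite set containing $B_r$. We index matrices by $I$ and write $e_i$ for the standard column vectors. The index $1$ is the identity element of $H$. Suppose we are given a homomorphism $\rho\colon H\to\GL_I(\F_2\langle t_0,t_1,t_2\rangle)$ so that
\begin{equation}\label{eq:rho}
\rho(h)e_1=e_h\ \text{ for }h\in B_r,\qquad\text{and}\qquad\deg\rho(h)_{ij}\leq|h|\ \text{ for all }h,i,j.
\end{equation}

Our alphabet consists of $t_0,t_1,t_2$ and letters $a_{ij}$ for $a\in\A$ and $i,j\in I$, with any computable well-order. Let $D=r+1$. Each $t_i$ has weight $1$, and
\[
\wt(a_{ij})=\begin{cases}10D\,\omega(a)+D&\text{if }i=1,\\ 10D\,\omega(a)&\text{if }i\neq1.\end{cases}
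\]
Let $\mu$ be the monoid homomorphism from $\W$ to matrices over the free algebra on this alphabet that extends $\rho$ and sends each atom $a$ to $(a_{ij})$. For $w=h_0a_1\cdots a_nh_n$, every monomial appearing in $\mu(w)$ has weight at most
\[
\|w\|=\sum\bigl(10D\,\omega(a_i)+D\bigr)+\sum|h_i|.
\]
Since $D>6\theta$, Proposition~\ref{prop:reduction} gives
\begin{equation}\label{eq:drop}
\bigl\|[aha']\bigr\|<10D\bigl(\omega(a)+\omega(a')\bigr)-D\leq\|aha'\|-3D.
\end{equation}
Thus each reduction in $\W$ lowers $\|\cdot\|$ by more than $3D$.

For $a,a'\in\A$ and $|h|\leq6\theta$, let $E(a,h,a')=\mu(aha')-\mu([aha'])$. By \eqref{eq:rho},
\[
E(a,h,a')_{ij}=a_{ih}\,a'_{1j}+\sum_{k}\sum_{l\neq1}a_{ik}\,\rho(h)_{kl}\,a'_{lj}-\mu([aha'])_{ij}.
\]
The monomial $a_{ih}a'_{1j}$ has larger weight than all of the others, by \eqref{eq:drop} and the inequality $|h|<D$. So the relation $E(a,h,a')_{ij}=0$ is a rule with left side $a_{ih}a'_{1j}$. Let $\cS(G,\rho)$ be the system of all these rules. It is computable, and no $t_i$ occurs in a left side. By Lemma~\ref{lem:normal} and Proposition~\ref{prop:reduction}, $\mu$ induces a homomorphism from $G$ to $\GL_I$ of the algebra of this system.

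\begin{proposition}\label{prop:complete}
The system $\cS(G,\rho)$ is complete.
\end{proposition}

\begin{proof}
The ambiguities are the words $z=a_{ih}\,a'_{1h'}\,a''_{1j}$ with $|h|,|h'|\leq6\theta$. Write $E=E(a,h,a')$ and $E'=E(a',h',a'')$. We must show that $E_{ih'}a''_{1j}-a_{ih}E'_{1j}$ lies in $I_z$.

Let $w_1=[aha']h'a''$ and $w_2=ah[a'h'a'']$ be the two reductions of $w=aha'h'a''$. Then
\[
E\,\rho(h')\mu(a'')-\mu(a)\rho(h)\,E'=\mu(w_2)-\mu(w_1).
\]
The $(i,j)$ entry of the left side is
\[
E_{ih'}a''_{1j}-a_{ih}E'_{1j}+\sum_k\sum_{l\neq1}\bigl(E_{ik}\,\rho(h')_{kl}\,a''_{lj}-a_{ik}\,\rho(h)_{kl}\,E'_{lj}\bigr).
\]
Compared with $z$, each term of the double sum loses weight $D$ because $l\neq1$, and gains at most $6\theta$ from $\rho$. So the double sum lies in $I_z$.

It remains to treat $\mu(w_2)-\mu(w_1)$. We have $\|w\|\leq\wt(z)+D+12\theta<\wt(z)+3D$, so $\|w_1\|$ and $\|w_2\|$ are less than $\wt(z)$. The words $w_1$ and $w_2$ reduce to a common word, through words with smaller $\|\cdot\|$. A reduction of a word $x\,bkb'\,y$ at the subword $bkb'$ changes its image by $\mu(x)E(b,k,b')\mu(y)$. The entries of this matrix are sums of multiples of rules whose leading monomials have weight at most $\|x\,bkb'\,y\|$. For the reductions in question this is less than $\wt(z)$. Hence the entries of $\mu(w_2)-\mu(w_1)$ lie in $I_z$.
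\end{proof}

The last lemma of the section will control the kernel.

\begin{lemma}\label{lem:survive}
Let $w=h_0a_1\cdots a_nh_n$ be reduced, with $n\geq1$ and $|h_i|\leq r$ for all $i$. Then the $(h_0,1)$ entry of $\mu(w)$ is the sum of the irreducible word
\[
(a_1)_{1h_1}(a_2)_{1h_2}\cdots(a_n)_{1h_n}
\]
and monomials of smaller weight.
\end{lemma}

\begin{proof}
Expand the matrix product. By \eqref{eq:rho}, the displayed word is the only term in which every atom has first index $1$. In any other term, each atom with a different first index loses weight $D$ and is preceded by at most $r$ letters $t_i$. The word is irreducible because $|h_i|>6\theta$ for $0<i<n$.
\end{proof}

\section{The main technical theorem}\label{sec:close}

In this section we enlarge a computable complete system to one whose algebra is finitely presented and simple. We need two definitions.

An algebra $R$ is an \emph{infinite sum ring} \cite{Wag} if it has elements $u,v,u^*,v^*$ and a unital endomorphism $z\mapsto z'$ with
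\[
u^*u=v^*v=1,\qquad u^*v=v^*u=0,\qquad uu^*+vv^*=1,\qquad z'=uzu^*+vz'v^*.
\]
We say that $R$ is \emph{separating} if for all linearly independent $z_1,\dots,z_k\in R$ there are $\lambda_1,\dots,\lambda_k,\xi\in R$ with $\lambda_iz_j\xi=\delta_{ij}$. By linear algebra, the same $\xi$ then works for every linearly independent family in the span of the $z_j$. A nonzero separating algebra is simple.

\begin{theorem}\label{thm:close}
Let $\cS_0$ be a computable complete system with three letters $t_0,t_1,t_2$ of weight $1$ that occur in no left side. Then $\cS_0$ is contained in a complete system $\cS$, on a larger alphabet, with the following properties:
\begin{enumerate}
\item the algebra $R$ of $\cS$ is generated by $t_0,t_1,t_2$ and is finitely presented,
\item $R$ is a separating infinite sum ring, and
\item each irreducible word for $\cS_0$ that involves no $t_i$ is irreducible for $\cS$.
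\end{enumerate}
\end{theorem}

The system $\cS$ will be infinite. Finitely many of its relations will describe a machine that derives all of the others.

\subsection{Machines}
Let $\Sigma=\{\mathtt0,\mathtt1,\mathtt2,\#,\square\}$. By a \emph{machine} we mean a deterministic Turing machine that works between two end markers $\lend$ and $\rend$, in the following format.

There is a finite tape alphabet $\Delta\supset\Sigma$, with a retraction $\Delta\to\Sigma$ that we call the \emph{input track}. There is also a disjoint copy $\bar\Delta$ of $\Delta$, used to the left of the head, and a finite set of states. Each state faces right or left. The \emph{moves} of a state $q$ have the form
\begin{align*}
qy&\Rightarrow\bar y_1\tilde q\quad\text{or}\quad q\rend\Rightarrow\tilde q\rend&&\text{if $q$ faces right},\\
\bar yq&\Rightarrow\tilde qy_1\quad\text{or}\quad\lend q\Rightarrow\lend\tilde q&&\text{if $q$ faces left},
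\end{align*}
where $y,y_1\in\Delta$ have the same input track. No two moves have the same left side. The initial state $q_0$ has the moves $q_0y\Rightarrow\bar yq_0$ for $y\in\Sigma$, one move at $\rend$, and no others. Only the moves $q_0y\Rightarrow\bar yq_0$ produce $q_0$. The final state $q_1$ has no moves. A string $\sigma\in\Sigma^*$ is \emph{accepted} if a sequence of moves takes $\lend q_0\sigma\rend$ to a word beginning with $\lend q_1$.

Let $L_0,L_1,\dots$ be a standard enumeration of the computably enumerable sets of strings in $\{\mathtt0,\mathtt1,\mathtt2,\#\}$. From $e$ we can effectively construct a machine $M_e$ with two properties: it accepts only strings $\sigma\square^j$ with $\sigma\in L_e$, and for each $\sigma\in L_e$ it accepts $\sigma\square^j$ for some $j$. The machine simply runs the $e$th program on $\sigma$, on additional tracks, as long as space permits.

A \emph{block} is a word $xqy$, where $q$ is a state, $x$ is a word in $\bar\Delta$ possibly preceded by $\lend$, and $y$ is a word in $\Delta$ possibly followed by $\rend$. Two blocks are \emph{equivalent} if they are related by moves and inverse moves. Moves preserve length, so equivalence classes are finite and computable.

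\subsection{The rules}
For each $e$ we define a system $\cS^e$. The letters of \emph{level $0$} are:
\begin{itemize}
\item the letters of $\cS_0$, with their given weights and order;
\item letters $u,v,u^*,v^*$ of weight $1$, with $u<v$;
\item the \emph{machine letters}, namely the states, tape letters, barred tape letters and end markers of $M_e$ and three more letters $c_1,c_2,c_3$, all of weight $2$, with $q_1$ the smallest and $q_0$ the next smallest; and
\item letters $\lambda_{n,i}$ and $\xi_n$ of weight $1$, for $n,i\geq1$.
\end{itemize}
Extend these requirements to a computable well-order. The alphabet $\sfA$ consists of one copy of this set for each level $j\geq0$, ordered first by level. The \emph{shift} $x\mapsto x'$ raises the level by one, and we set $\wt(x')=2\wt(x)$. The shift extends to an endomorphism of $\F_2\langle\sfA\rangle$ that preserves the order on words.

Choose a computable injection $m\colon\sfA\to\mathbb N$ with decidable image and with $m(x)\geq\wt(x)$. Choose a computable enumeration $w_1,w_2,\dots$, without repetition, of all words in $\sfA$. Let $\sfA_n$ be obtained from $\sfA$ by deleting the letters $\lambda_{k,i}$ and $\xi_k$ with $k\geq n$, at all levels.

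The system $\cS^e$ consists of the following rules and all of their iterated shifts.

\begin{enumerate}[label=(R\arabic*),itemsep=1ex]
\item \emph{The rules of $\cS_0$.}

\item \emph{Names.} For each $x\in\sfA\setminus\{t_0,t_1,t_2\}$, the rule $t_0\,t_1^{m(x)}\,t_2\to x$.

\item \emph{Sums.} For each $x\in\sfA$ and $n\geq0$, the rules
\begin{gather*}
u^*u\to1,\qquad v^*v\to1,\qquad u^*v\to0,\qquad v^*u\to0,\qquad vv^*\to1+uu^*,\\
x'u\to ux,\qquad x'v\to vx',\qquad x'v^*\to v^*x',\qquad u^*(v^*)^nx'\to xu^*(v^*)^n.
\end{gather*}

\item \emph{The machine.} Each block that is not the least in its equivalence class is rewritten to the least one. In addition, we have $\lend q_0\to c_1+c_2$ and $\lend q_1\to0$, and for $i\in\{0,1,2\}$ the \emph{printing rules}
\[
\begin{array}{llll}
c_1\mathtt i\to c_1,& c_1\#\to c_1+c_2,& c_1\square\to c_1,& c_1\rend\to0,\\
c_2\mathtt i\to t_ic_2,& c_2\#\to c_3,& c_2\square\to c_2,& c_2\rend\to1,\\
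c_3\mathtt i\to c_3,& c_3\#\to c_3,& c_3\square\to c_3,& c_3\rend\to1.
\end{array}
\]

\item \emph{Selectors.} For all $n$ and $i$, and each irreducible word $w_j$ in the alphabet $\sfA_n$, the rule
\[
\lambda_{n,i}\,w_j\,\xi_n\to\delta_{ij}.
\]
\end{enumerate}

In (R5), irreducibility refers to the entire system. This is not circular, because it depends only on left sides that are shorter than the one being defined. The same induction on length shows that $\cS^e$ is computable, uniformly in $e$.

\ip{Spellings}
For $f\in\F_2\langle\sfA\rangle$, let $\hat f$ be obtained by replacing each letter $x$ other than $t_0,t_1,t_2$ with its name $t_0t_1^{m(x)}t_2$. Consider a rule $z_0\to z_1+\dots+z_k$, with the words $z_j$ listed in decreasing order. Its \emph{spelling} is the string $\sigma_0\#\sigma_1\#\cdots\#\sigma_k$, where $\sigma_j$ is the sequence of subscripts in $\hat z_j$. In the printing rules, $c_1$ skips a summand, $c_2$ prints one, and $c_3$ erases the remainder. Thus, if $\sigma$ is the spelling of $w\to f$, then
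\begin{equation}\label{eq:print}
(c_1+c_2)\,\sigma\,\square^j\,\rend\quad\text{can be rewritten to}\quad\hat w+\hat f.
\end{equation}

\ip{The fixed point}
The set of spellings of rules of $\cS^e$ is computably enumerable, uniformly in $e$. By Kleene's recursion theorem, there is an $e$ for which this set is $L_e$. We fix such an $e$ and set $\cS=\cS^e$.

\subsection{Completeness}

\begin{lemma}\label{lem:Scomplete}
The system $\cS$ is complete.
\end{lemma}

\begin{proof}
The shift of a resolvable ambiguity is resolvable. So we may assume that one of the two rules in the ambiguity is on the list (R1)--(R5), unshifted.

\ip{Case 1: Selectors}
An unshifted selector $\lambda_{n,i}w\xi_n$ takes part in no ambiguity. The other left side cannot lie inside the irreducible word $w$. So it contains $\lambda_{n,i}$ or $\xi_n$, and must be an unshifted selector $\lambda_{k,j}\tilde w\xi_k$. If the two occurrences begin or end at the same position, then $k=n$ and they coincide. Neither lies in the interior of the other. In the remaining case, $w$ contains an end letter of the second selector and $\tilde w$ contains an end letter of the first. This gives $k<n$ and $n<k$.

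\medskip
The letters of level $0$ that occur in the left sides of (R1), (R2), (R3) and (R4) form four disjoint sets. Of these four families, only (R3) has letters of positive level in its left sides. So we can treat the families separately.

\ip{Case 2: The rules of $\cS_0$ and the names}
The ambiguities of (R1) are resolvable by hypothesis, and (R2) has none.

\ip{Case 3: Sums}
The ambiguities within (R3) are listed below, together with an element to which both results can be rewritten. We write $y_n=u^*(v^*)^n$ and $y_{-1}=0$.
\[
\begin{array}{c|c@{\qquad\quad}c|c@{\qquad\quad}c|c}
u^*vv^*&0& x'vv^*&x'+uxu^*& y_nx'u&\delta_{n0}\,x\\
v^*vv^*&v^*& x'v^*u&0& y_nx'v&xy_{n-1}\\
vv^*u&0& x'v^*v&x'& y_nx'v^*&xy_{n+1}\\
vv^*v&v&&&&
\end{array}
\]
The ambiguities between (R3) and the shift of a rule $w\to f$ are $w'u$, $w'v$, $w'v^*$ and $y_nw'$. Both results can be rewritten to $uf$, $vf'$, $v^*f'$ and $fy_n$, respectively.

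\ip{Case 4: The machine}
No block begins with a letter of $\Delta\cup\{\rend\}$, so the printing rules take part in no ambiguity. The remaining left sides are blocks. Since different letters are used on the two sides of a state, two overlapping blocks share their state, and their union $z$ is a block. If both rules replace a block by an equivalent one, then both results can be rewritten to the least block equivalent to $z$.

In the remaining case, $z=\lend q_ky$ with $k\in\{0,1\}$, one rule has left side $\lend q_k$, and the other produces an equivalent block $\tilde z<z$. If $k=1$, then by our choice of order $\tilde z$ also begins with $\lend q_1$, and both results can be rewritten to $0$.

Suppose $k=0$, so that $\tilde z$ begins with $\lend q_0$ or $\lend q_1$. If $y$ were not of the form $\tau\rend$ with $\tau\in\Sigma^*$, then the class of $z$ would consist only of the blocks obtained by moving $q_0$ to the right, and there would be no such $\tilde z$. So $y=\tau\rend$. If $\tilde z$ began with $\lend q_0$, then it would have the same form by the same argument, and comparing input tracks would give $\tilde z=z$. Thus $\tilde z$ begins with $\lend q_1$ and can be rewritten to $0$.

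The machine is deterministic and $\tilde z$ admits no move, so every block equivalent to $\tilde z$ leads to it by forward moves. Hence $\tau$ is accepted. By the choice of $e$, we have $\tau=\sigma\square^j$, where $\sigma$ is the spelling of a rule $w\to f$ of $\cS$. By \eqref{eq:print}, it remains to show that $\hat w+\hat f\in I_z$. Each word listed in $\sigma$ has weight at most the length of $\sigma$, which is less than $\wt(z)$. Therefore (R2) gives $\hat w+\hat f\equiv w+f$ modulo $I_z$, and $w+f\in I_z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:close}]
The system $\cS$ is complete by Lemma~\ref{lem:Scomplete}, and (3) is clear from the list of left sides.

For (2), the set of rules is closed under the shift, so the shift induces an endomorphism of $R$. By (R3) we have $z'u=uz$ and $z'v=vz'$ for all $z\in R$. Hence $z'=z'(uu^*+vv^*)=uzu^*+vz'v^*$, and $R$ is an infinite sum ring. Any finite subset of $R$ lies in the span of finitely many irreducible words $w_j$, and these lie in some alphabet $\sfA_n$. The relations $\lambda_{n,i}w_j\xi_n=\delta_{ij}$ then show that $R$ is separating.

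For (1), the rules (R2) show that $R$ is generated by $t_0,t_1,t_2$, with a defining relation $\hat w=\hat f$ for each rule $w\to f$. Let $\tilde R$ be the algebra with the same generators and with only the following relations, written out using names: the two sides of each move of $M_e$ are equal, $\lend q_0=c_1+c_2$, $\lend q_1=0$, and the printing rules hold. These are finitely many relations, and they hold in $R$.

Let $w\to f$ be any rule of $\cS$, with spelling $\sigma$. Then $\sigma\square^j$ is accepted for some $j$. In $\tilde R$, the name of $\lend q_0\sigma\square^j\rend$ is therefore equal to $0$. By \eqref{eq:print} it is also equal to $\hat w+\hat f$. Thus $\tilde R=R$.
\end{proof}

\section{Unit groups}\label{sec:units}

The goal of this section is the following theorem. We write $\E_m(R)$ for the subgroup of $\GL_m(R)$ generated by the elementary matrices. In characteristic $2$ it contains the permutation matrices.

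\begin{theorem}\label{thm:units}
Let $R$ be a nonzero, finitely presented, separating infinite sum ring over $\F_2$. Then $R^\times$ is an infinite, finitely presented simple group, and $R^\times\cong\GL_m(R)=\E_m(R)$ for all $m\geq4$.
\end{theorem}

Fix such an $R$. Recall that the Steinberg group $\St_m(R)$ has generators $x_{ij}(z)$, for $i\neq j$ and $z\in R$, which are additive in $z$. The other relations are $[x_{ij}(y),x_{jk}(z)]=x_{ik}(yz)$ for $i\neq k$, and $[x_{ij}(y),x_{kl}(z)]=1$ for $i\neq l$ and $j\neq k$. We use the same symbols for elementary matrices.

The $K$--groups of an infinite sum ring vanish, by the Eilenberg swindle \cite{Wag}. In particular $K_1(R)=K_2(R)=0$. Our task is to bring this stable fact down to a fixed rank. We do so with a complex of frames, which is the classical tool for such stability arguments; compare \cite{Kha}.

\subsection{Splitting a coordinate}
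The elements $u$ and $v$ give an isomorphism $R^2\cong R$ of right modules. So $R^m\cong R$ and $\GL_m(R)\cong R^\times$ for all $m\geq1$, and $R$ is infinite-dimensional. The next lemma rests on a form of Morita invariance for Steinberg groups; compare \cite{Vor}.

\begin{lemma}\label{lem:refine}
Let $m\geq4$. Then $\GL_{m-1}(R)\subset\E_m(R)$, and the kernel of $\St_{m-1}(R)\to\GL_{m-1}(R)$ has trivial image in $\St_m(R)$.
\end{lemma}

\begin{proof}
We construct a homomorphism $\St_{m+1}(R)\to\St_m(R)$ that fixes the $x_{ij}(z)$ with $i,j<m$. It will cover the isomorphism $\GL_{m+1}(R)\to\GL_m(R)$ that merges the last two coordinates. Iterating this construction, the lemma follows from $K_1(R)=K_2(R)=0$.

Let $i,j,k$ denote indices less than $m$, and let $\alpha,\beta\in\{m,m+1\}$. Put $u_m=u$ and $u_{m+1}=v$. In $\St_m(R)$ we define
\[
X_{ij}(z)=x_{ij}(z),\qquad X_{i\alpha}(z)=x_{im}(zu_\alpha^*),\qquad X_{\alpha i}(z)=x_{mi}(u_\alpha z).
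\]
These satisfy all of the Steinberg relations in which only they appear.

For $\alpha\neq\beta$, let $C_k(y,z)=[X_{\alpha k}(y),X_{k\beta}(z)]$. Its matrix is diagonal, with entries $1,\dots,1,1+u_\alpha yzu_\beta^*$. For $j\neq k$, it normalizes the subgroups $x_{kj}(R)x_{mj}(R)$ and $x_{jk}(R)x_{jm}(R)$, which inject into $\GL_m(R)$. It commutes with $x_{ij}(R)$ for $i,j\neq k$. The remaining generators are commutators of elements of these subgroups. Hence $C_k(y,z)$ conjugates every generator in the way that its matrix does. This is the action on $X_{ij}$, $X_{i\alpha}$, $X_{i\beta}$, $X_{\alpha i}$ and $X_{\beta i}$ that the Steinberg relations prescribe for $x_{\alpha\beta}(yz)$.

For $j\neq k$, we conjugate $X_{k\beta}(z)=[X_{kj}(z),X_{j\beta}(1)]$ by $X_{\alpha k}(y)$, which commutes with $X_{j\beta}(1)$. The result is
\[
[X_{kj}(z)X_{\alpha j}(yz),X_{j\beta}(1)]=C_j(yz,1)\,X_{k\beta}(z).
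\]
Thus $C_k(y,z)=C_j(yz,1)$. It follows that $C_k(y,z)$ depends only on $yz$, and we call it $X_{\alpha\beta}(yz)$. The function $X_{\alpha\beta}$ is additive because its values commute with $X_{\alpha k}(R)$. All of the relations of $\St_{m+1}(R)$ now hold.
\end{proof}

\subsection{Frames}
A \emph{$k$--frame} in $R^m$ is a tuple of $k$ vectors for which the associated map $R^k\to R^m$ is split injective and not surjective. Let $\mathcal F_m$ be the simplicial complex whose simplices are the underlying sets of frames.

\begin{lemma}\label{lem:frames}
For $k<m$, the group $\GL_m(R)$ acts transitively on $k$--frames. The complex $\mathcal F_m$ is contractible.
\end{lemma}

\begin{proof}
For transitivity, it is enough to show that each nonzero, finitely generated projective module $P$ is isomorphic to $R$. Since $R^n\cong R$, we may write $P=pR$ with $p$ a nonzero idempotent. There are $\lambda$ and $\xi$ with $\lambda p\xi=1$, so $R$ is a summand of $P$. Thus $P\cong qR\oplus R$ for an idempotent $q$. The infinite sum identity gives $q'R\cong qR\oplus q'R$. Adding $(1-q')R$ to both sides gives $R\cong qR\oplus R\cong P$.

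For contractibility, we show that any finite set of frames can be extended by a common vector, so that each finite subcomplex lies in a cone. Identify $R^m$ with $R$. For each given frame $\sigma$, choose an idempotent $p_\sigma$ whose kernel is the span of $\sigma$. Since $p_\sigma R\cong R$, there is a $z_\sigma\in p_\sigma R$ that is linearly independent of $p_\sigma$. Apply the separating property to a basis for the span of all of the $p_\sigma$ and $z_\sigma$. For the resulting $\xi$, each pair $(p_\sigma\xi,z_\sigma\xi)$ defines a split injection $R^2\to p_\sigma R$. Hence $(\sigma,\xi)$ is a frame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:units}]
We proceed in three steps.

\ip{Step 1: Generation}
Let $m\geq4$. The complex $\mathcal F_m$ is connected and $\GL_m(R)$ is transitive on its oriented edges. So $\GL_m(R)$ is generated by the stabilizer of $e_m$ and a transposition. The stabilizer is generated by $\GL_{m-1}(R)$ and the matrices $x_{mj}(z)$. By Lemma~\ref{lem:refine}, $\GL_m(R)=\E_m(R)$. This group is infinite because $R$ is.

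\ip{Step 2: Finite presentation}
The group $\St_6(R)$ is finitely presented because $R$ is \cite[Theorem~3]{KM}. We will show that the kernel $K$ of $\St_6(R)\to\GL_6(R)$ is trivial.

Let $P_i\leq\St_6(R)$ be generated by the $x_{kl}(z)$ with $l\neq i$. It is the product of the row subgroup generated by the $x_{il}(z)$ with the image of a copy of $\St_5(R)$. By Step 1 and Lemma~\ref{lem:refine}, $P_i$ maps isomorphically onto the stabilizer of $e_i$. By Step 1 with $m=4$, the group $P_1\cap P_2$ maps onto the stabilizer of $(e_1,e_2)$.

Since $\St_6(\F_2)=\GL_6(\F_2)$, the permutation matrices lift to a subgroup of $\St_6(R)$ that permutes the indices of the generators \cite[\S9]{Miln}. This subgroup permutes six points $\tilde e_1,\dots,\tilde e_6$ of $\St_6(R)/P_1$, where $\tilde e_i$ has stabilizer $P_i$. Let $\tilde{\mathcal F}$ be the complex with vertex set $\St_6(R)/P_1$ whose simplices are the translates of the faces of $\{\tilde e_1,\tilde e_2,\tilde e_3\}$. It is connected because $P_1$ and $P_2$ generate $\St_6(R)$.

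There is an equivariant map from $\tilde{\mathcal F}$ to the $2$--skeleton of $\mathcal F_6$. The edges at $\tilde e_1$ are indexed by $P_1/(P_1\cap P_2)$, so they correspond bijectively to the edges at $e_1$. Each triangle at $e_1$ lifts to a triangle at $\tilde e_1$, by transitivity on $3$--frames. So the map is a covering, and by Lemma~\ref{lem:frames} it is an isomorphism. Therefore $K$ fixes $\tilde e_1$. Since $P_1$ injects, $K=1$.

\ip{Step 3: Simplicity}
Let $g\neq1$ lie in a normal subgroup $N$ of $R^\times$. The elements $1$ and $g$ are linearly independent over $\F_2$. Extend them to an independent family $1,g,z_3,z_4$ so that $g^{-1}$ lies in the span of the first three. The separating property gives a frame $(\xi,g\xi,z_3\xi)$ in the module $R$. Extend it to a basis $e_1,\dots,e_4$, with dual basis $e_i^*$, and so identify $R^\times$ with $\GL_4(R)$.

We have $ge_1=e_2$, and the covector $\eta=e_4^*g^{-1}$ vanishes on $e_1$ and $e_2$. Hence $N$ contains
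\[
c=[g,x_{14}(1)]=1+e_2\eta+e_1e_4^*.
\]
It then contains $[x_{21}(z),c]=x_{24}(z)$ for every $z\in R$. Conjugating by permutation matrices gives $N=\E_4(R)=\GL_4(R)$.
\end{proof}

\section{Proof of the general theorem}\label{sec:proof}

We now assemble the pieces. What remains is to choose $r$ and $\rho$.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $G$ be one of the groups $G_i$. By Lemmas~\ref{lem:H} and~\ref{lem:system} and Proposition~\ref{prop:exact}, there is a Schottky subgroup $H$ with basis $s_1,\dots,s_6$ and a computable, exact, geometric projection system on $G/H$. Let $\theta$ be its constant.

\ip{Step 1: The choice of $r$}
The action is cobounded and $\X$ is hyperbolic. So there is an $\ell'$ such that each element of translation length at most $\ell$ has a conjugate $g$ with $d(o,go)\leq\ell'$. Nearest-point projection to the sets $xHo$ is uniformly coarsely Lipschitz, and the projection system is geometric. By \eqref{eq:entries}, there is an $r\geq6\theta$ so that the reduced word for each such $g$ has $|h_i|\leq r$ for all $i$.

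\ip{Step 2: The choice of $\rho$}
Let $J=\{j_1,j_2,j_3,j_4\}$ and $I=B_r\sqcup J$. Left multiplication by $s_k$ is a partial bijection of $B_r$ that is not everywhere defined. For $k\leq5$, extend it to a permutation $\tau_k$ of $B_r$. For $k=6$, extend it to a permutation $\tau_6$ of $B_r\cup\{j_1\}$ that moves $j_1$. We regard the $\tau_k$ as permutation matrices indexed by $I$. Let $U_1,\dots,U_5$ be the matrices
\[
x_{j_1j_2}(t_0),\quad x_{j_1j_2}(t_1),\quad x_{j_1j_2}(t_2),\quad x_{j_1j_2}(1),\quad (j_1\,j_2\,j_3\,j_4).
\]
By the Steinberg relations, these generate $\E_J(\F_2\langle t_0,t_1,t_2\rangle)$. Set $\rho(s_k)=\tau_kU_k$ for $k\leq5$, and $\rho(s_6)=\tau_6$. Then \eqref{eq:rho} holds.

\ip{Step 3: The group $Q$}
Let $\cS_0$ be the union of the systems $\cS(G_i,\rho_i)$, which share only the letters $t_0,t_1,t_2$, together with the multiplication table of $\Lambda$. The latter has a letter $\langle\gamma\rangle$ of weight $1$ for each $\gamma\neq1$ in $\Lambda$, and rules $\langle\gamma_1\rangle\langle\gamma_2\rangle\to\langle\gamma_1\gamma_2\rangle$, where $\langle1\rangle$ is the empty word. This system is computable, and it is complete by Proposition~\ref{prop:complete}.

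Let $R$ be the algebra given by Theorem~\ref{thm:close}, and let $Q=R^\times$. By Theorem~\ref{thm:units}, the group $Q$ is infinite, finitely presented and simple. It contains $\Lambda$ because the words $\langle\gamma\rangle$ are irreducible. For each $G=G_i$ we have a homomorphism $\mu\colon G\to\GL_I(R)\cong Q$.

\ip{Step 4: Surjectivity}
The image of $\langle s_1,\dots,s_5\rangle$ lies in $\Sym(B_r)\times\E_J(R)$. Since the $t_i$ generate $R$, it projects onto the second factor. It therefore meets $\E_J(R)$ in a normal subgroup of finite index. As $\E_J(R)\cong Q$ is infinite and simple, $\mu(H)$ contains $\E_J(R)$, and hence each $\tau_k$.

The group generated by the $\tau_k$ fixes $j_2$ and is transitive on $B_r\cup\{j_1\}$. So $\mu(H)$ contains $x_{ij_2}(R)$ and $x_{j_2i}(R)$ for all $i\neq j_2$. These generate $\E_I(R)=\GL_I(R)$.

\ip{Step 5: The kernel}
Let $g\neq1$ have translation length at most $\ell$. After conjugating, we may assume that its reduced word $h_0a_1\cdots a_nh_n$ has $|h_i|\leq r$ for all $i$. If $n=0$, then $\mu(g)e_1=e_g\neq e_1$. If $n\geq1$, then by Lemma~\ref{lem:survive} and Theorem~\ref{thm:close}(3), some entry of $\mu(g)$ is the sum of a nonempty irreducible word and smaller words. By the diamond lemma this entry is neither $0$ nor $1$. In both cases $\mu(g)\neq1$.
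\end{proof}

\section{Applications}\label{sec:apps}

We now verify (E1) and (E2) for mapping class groups and for $\Out(F_n)$, and deduce the results stated in the introduction. Constants in this section may depend on the Schottky subgroup $H$.

\subsection{Mapping class groups}
Let $S$ be as in Theorem~\ref{thm:main}, and let $G$ be either $\Mod(S)$ or the extended mapping class group, modulo the kernel of the action on the curve graph. This kernel is the center of $\Mod(S)$.

\begin{proposition}\label{prop:mod}
The action of $G$ on the curve graph is admissible.
\end{proposition}

\begin{proof}
The curve graph is hyperbolic \cite{MM1}, pseudo-Anosov elements are WPD \cite{BF02}, and the word problem is solvable \cite{FM}. A finite normal subgroup commutes with a power of each Dehn twist, so it fixes every curve and is trivial in $G$.

Let $H$ be a Schottky subgroup. Distances in the curve graph are computable \cite{Sha}. A nearest point $ho$ to $go$ satisfies $d(o,ho)\leq2d(o,go)$, which bounds $|h|$. So a finite search gives (E1).

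For (E2) we use subsurface projections \cite{MM2}. Fix a marking $\mathfrak m$ with $o$ among its base curves. For a subsurface $V$ and $x,y\in G$, write $\delta_V(x,y)$ for the distance between the projections of $x\mathfrak m$ and $y\mathfrak m$ to the curve graph of $V$. The group $H$ is convex cocompact, so there is a constant $C$ with $\delta_V(1,h)\leq C$ for all $h\in H$ and all proper $V$; see \cite{KL}.

Let $x_1o$ and $x_2o$, with $x_1,x_2\in xH$, be nearest points to $o$ and $go$ in $xHo$, and suppose they are more than $K$ apart. If $K$ is large, the geodesics $[o,x_1o]$ and $[x_2o,go]$ are more than $2$ apart. So, for each proper $V$, one of them consists of curves that cut $V$. After increasing $C$, the bounded geodesic image theorem \cite[Theorem~3.1]{MM2} gives $\delta_V(1,x_1)\leq C$ or $\delta_V(x_2,g)\leq C$. In either case
\[
\delta_V(1,x_1)\leq\delta_V(1,g)+2C.
\]
We may assume that the same inequality holds for $V=S$, since $[o,go]$ passes near $x_1o$. The distance formula \cite[Theorem~6.12]{MM2} now bounds the word length of $x_1$ by a linear function of the word length of $g$. The corresponding ball in $G$ is the finite set required by (E2).
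\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:general} to $G$, and let $N$ be the preimage of the kernel in $\Mod(S)$. An element with positive translation length on the curve graph is pseudo-Anosov.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Let $\Pi=\pi_1(S_{g,0})$. By the Dehn--Nielsen--Baer theorem, $\Aut(\Pi)$ is the extended mapping class group of $S_{g,1}$, and the inner automorphisms form the point-pushing subgroup \cite{FM}. Proposition~\ref{prop:mod} and Theorem~\ref{thm:general} give a surjection $\Aut(\Pi)\to Q$. The push along a simple loop is reducible, so it has nontrivial image. Since $Q$ is simple, the normal subgroup $\Pi$ maps onto $Q$. The kernel of $\Pi\to Q$ is normal in $\Aut(\Pi)$, hence characteristic.
\end{proof}

\subsection{Outer automorphism groups}
Let $n\geq3$. Bestvina--Feighn proved that the free factor graph $\X$ is hyperbolic, that its loxodromic elements are the fully irreducible automorphisms, and that these are WPD \cite[Theorem~9.3]{BF14}. The group $\Out(F_n)$ has solvable word problem and no nontrivial finite normal subgroup. So Theorem~\ref{thm:out} follows from Theorem~\ref{thm:general} and the next proposition.

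\begin{proposition}
The action of $\Out(F_n)$ on the free factor graph is effective.
\end{proposition}

\begin{proof}
Let $d_L$ be the asymmetric Lipschitz metric on Outer space, and let $y_0$ be the standard rose. Let $\Phi$ be the coarsely equivariant projection from Outer space to $\X$, with $\Phi(y_0)=o$. We use three facts.
\begin{enumerate}
\item The map $\Phi$ is coarsely Lipschitz, and it sends folding paths uniformly Hausdorff close to geodesics. Any two points of Outer space are joined by a geodesic that consists of a path in one simplex followed by a folding path \cite{BF14}.
\item If $\gamma$ is a folding path and $d_L(y,z)\leq d_L(y,\gamma)$, then the nearest points to $\Phi(y)$ and $\Phi(z)$ in $\Phi(\gamma)$ are uniformly close. See \cite[Proposition~7.2]{BF14} and \cite[Lemma~4.2]{DT}.
\item If $H$ is a Schottky subgroup, there is an $A$ so that geodesics between points of $Hy_0$ stay within symmetrized distance $A$ of $Hy_0$ \cite[Theorem~4.1]{DT}.
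\end{enumerate}

We claim that there is a $K$ with the following property:
\begin{equation}\label{eq:contract}
\parbox{0.8\textwidth}{if $d_L(y,z)\leq d_L(y,Hy_0)-A$, then nearest points $ho$ and $h'o$ to $\Phi(y)$ and $\Phi(z)$ in $Ho$ are at most $K$ apart.}
\end{equation}
Indeed, let $\gamma$ be the folding part of a geodesic from $hy_0$ to $h'y_0$. By (3), $d_L(y,z)\leq d_L(y,\gamma)$. By (1), the nearest points to $\Phi(y)$ and $\Phi(z)$ in $\Phi(\gamma)$ are close to $ho$ and $h'o$. Now apply (2).

The number $\exp d_L(y_0,gy_0)$ is rational and computable, since it is the maximal stretch of a finite list of loops \cite{FrM}. An element $g$ with $d_L(y_0,gy_0)\leq T$, or its inverse, has a representative that sends each basis element to a word of length at most $e^T+2$. So we can list the finitely many such $g$.

Suppose that $o$ and $go$ have nearest points in $xHo$ that are more than $K$ apart. Translating \eqref{eq:contract} by $x$ gives $d_L(y_0,xHy_0)<d_L(y_0,gy_0)+A$. This proves (E2).

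For (E1), find an $h\in H$ that minimizes $d_L(gy_0,hy_0)$. The search is finite, because the inequality $d_L(gy_0,hy_0)\leq d_L(gy_0,y_0)$ bounds $d(o,ho)$, and hence $|h|$. If the minimum is at most $A$, then $go$ is close to $ho$ and we are done. Otherwise, let $z$ be the point on a geodesic from $gy_0$ to $hy_0$ with $d_L(z,hy_0)=A$. Then $\Phi(z)$ is close to $ho$. By \eqref{eq:contract}, the nearest points to $go$ in $Ho$ are also close to $ho$. After increasing $K$, this proves (E1).
\end{proof}

\end{document}
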